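# Periodic cyclic homology of group algebras as singular homology

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Grothendieck proved two comparison theorems for a smooth complex variety: infinitesimal cohomology is de Rham cohomology, and de Rham cohomology is singular cohomology. Cortiñas [6] found the noncommutative form of the first. For every algebra $A$ over a field $k$ of characteristic zero,
$$H^n_{inf}(A,O/[O,O])\cong HP_n(A)\qquad(n\ge0).\tag{1}$$
The present paper concerns the second, for group algebras. If the classifying space $BG$ is a finite complex, then $kG$ is homologically smooth, and the expected comparison is
$$H^n_{inf}(kG,O/[O,O])\cong\bigoplus_{i\equiv n\ (2)}H_i(BG;k).\tag{2}$$
In view of (1), this is the content of Burghelea's conjecture of 1985 [5]. We prove (2) for every group of finite cohomological dimension that satisfies one of the following conditions (Theorem 5.0).

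- **(a)** Its finitely generated subgroups are residually finite.
- **(b)** For at least one prime $p$, it has no subgroup isomorphic to $\mathbb Z[1/p]$.
- **(c)** The centralizers of its elements of infinite order are of type $FP$ over $\mathbb Q$.

Write $C_g$ for the centralizer of an element $g$ of infinite order. What we show in each case is the bound
$$\operatorname{cd}_{\mathbb Q}\,C_g/\langle g\rangle\le\operatorname{cd}G-1.\tag{3}$$
The argument for (c) has an unconditional consequence (Corollary 4.1):
$$\text{the centre of a group of type }FP\text{ is finitely generated.}\tag{4}$$
To our knowledge (4) was open even for fundamental groups of closed aspherical manifolds. We also show, for every group $G$ and all $n,m\ge0$, that the Chern character
$$K_n(kG)\to HC_{n+2m}(kG)\tag{5}$$
is supported on the conjugacy classes of finite order (Theorem 6.0).

We do not prove Burghelea's conjecture in full generality. Remark 5.1 describes the case that remains.

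The conjecture had been verified class by class. Eckmann [7] treated solvable groups, linear groups in characteristic zero and groups of dimension two, and Ji [11] treated hyperbolic and arithmetic groups. Engel and Marcinkowski [9] added several geometric families, and gave a counterexample of type $F_\infty$ and infinite dimension. Conditions (a) and (b) assume no geometry. They cover linear groups in every characteristic, $\operatorname{Out}(F_n)$ in the virtual form of Theorem 5.0, and all groups whose abelian subgroups are finitely generated. Our proof for them rests on Brown's localization theorem [4]. Condition (b) resembles Linnell's divisibility condition [13] for the Bass trace conjecture [2].

Case (c) and statement (5) rest on a vanishing theorem for cycles made of short steps. It is proved by Papasoglu's method of minimal separating sets [17], with the control of constants of Nabutovsky [15], randomized as in [1] and [3]. For $n=m=0$, statement (5) is the Bass conjecture. As we recall it, that conjecture was proved in a 2026 preprint of OpenAI [16] by means of a vanishing theorem of this kind. We therefore claim no priority for Theorem 3.0 or for the case $n=0$ of (5). Not having that text at hand, we give a complete proof of what we use. The results offered as new are (2) and (3) under (a), (b) or (c), statement (4), and (5) for $n\ge1$.

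Section 1 fixes notation and recalls Burghelea's calculation. Section 2 shows that a failure of (3) forces $g$ to have roots of every prime power order. Section 3 contains the vanishing theorem, and section 4 applies it to groups of type $FP$. The comparison (2) is deduced in section 5, and the Chern character is treated in section 6.

## 1. Notation and definitions

**Conventions 1.0.** Throughout, $k$ is a field of characteristic zero, and cyclic homology is taken over $k$. We write $\operatorname{cd}$ and $\operatorname{cd}_{\mathbb Q}$ for cohomological dimension over $\mathbb Z$ and over $\mathbb Q$. A module is $FP_\infty$ if it has a resolution by finitely generated projectives. A group is $FP_\infty$ over a ring if the trivial module is, and it is $FP$ if in addition its cohomological dimension over that ring is finite. When no ring is named, we mean $\mathbb Z$. A group with a finite classifying space is of type $FP$.

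**Central pairs 1.1.** A *central pair* $(C,g)$ is a group $C$ together with a central element $g$ of infinite order. We put $N=C/\langle g\rangle$ and write $e\in H^2(N;\mathbb Z)$ for the class of the extension. For every $N$-module $M$ there is the Gysin sequence
$$H^{i+1}(C;M)\to H^i(N;M)\xrightarrow{\ \cup e\ }H^{i+2}(N;M)\to H^{i+2}(C;M).\tag{6}$$
Suppose a subgroup $C_0\subset C$ contains $g^q$, where $q\ge1$. Let $e_0$ be the class of the pair $(C_0,g^q)$, and let $\pi:C_0/\langle g^q\rangle\to N$ be the natural map. The inclusion $\langle g^q\rangle\subset\langle g\rangle$ is multiplication by $q$, so
$$\pi^*e=q\,e_0.\tag{7}$$
We call the pair $(C,g)$ *nilpotent* if some power of $e$ vanishes in $H^*(N;\mathbb Q)$.

**Lemma 1.2.** *Let $(C,g)$ be a central pair with $\operatorname{cd}_{\mathbb Q}C\le d$.*

*i) If $(C,g)$ is nilpotent, then $\operatorname{cd}_{\mathbb Q}N\le d-1$.*

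*ii) If $C_0\ni g^q$ has finite index and $(C_0,g^q)$ is nilpotent, then so is $(C,g)$.*

*iii) If $(C_0,g)$ is nilpotent for every finitely generated subgroup $C_0\ni g$, then so is $(C,g)$.*

*Proof.* By (6), cup product with $e$ is injective on $H^i(N;M)$ for $i\ge d$ and every $\mathbb QN$-module $M$. This gives i).

In ii), the map $\pi$ has finite kernel and image of finite index. It is therefore injective on rational cohomology, and (7) applies.

In iii), part i) and the compatibility of homology with directed unions give $H_i(N;\mathbb Q)=0$ for $i\ge d$. ∎

**Alternating chains 1.3.** Let a group $N$ act freely on a nonempty set $V$. Write $\Lambda_n(V)$ for the $k$-vector space spanned by the symbols $v_0\wedge\dots\wedge v_n$, with the simplicial boundary. This complex is a resolution of $k$. Its terms are projective $kN$-modules, because nonempty finite subsets of $V$ have finite stabilizers. Hence the coinvariants $\Lambda_*(V)_N$ compute $H_*(N;k)$.

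**Burghelea's calculation 1.4** ([5]; see also [14, Ch. 7]). The Hochschild and cyclic complexes of $kG$ split over the conjugacy classes of $G$, compatibly with the periodicity operator $S$. The summand of $HH_n(kG)$ at the class of $g$ is $H_n(C_g;k)$. With $N_g=C_g/\langle g\rangle$, the summand of cyclic homology is
$$HC_n(kG)_g\cong\begin{cases}\bigoplus_{i\ge0}H_{n-2i}(C_g;k)&\text{if $g$ has finite order,}\\ H_n(N_g;k)&\text{if $g$ has infinite order.}\end{cases}\tag{8}$$

Section 6 needs the second isomorphism on chains. Put $V=\langle g\rangle\backslash G$, on which $N_g$ acts freely. Given a tuple $(g_0,\dots,g_n)$ with $xg_0\cdots g_nx^{-1}=g$, set
$$\theta(g_0,\dots,g_n)=v_0\wedge\dots\wedge v_n,\qquad v_i=\langle g\rangle xg_0\cdots g_i.\tag{9}$$
This defines a chain map from the $g$-summand of Connes' complex to $\Lambda_*(V)_{N_g}$.

To see that $\theta$ is a quasi-isomorphism, consider the cyclic set $\langle g\rangle\backslash G^{\bullet+1}$, with rotation $(y_0,\dots,y_n)\mapsto(g^{-1}y_n,y_0,\dots,y_{n-1})$. Its Hochschild homology is $H_*(\langle g\rangle;k)$, and Connes' operator maps $H_0$ isomorphically onto $H_1$. So its Connes complex is a projective resolution of $k$ over $kN_g$. The source of $\theta$ is the complex of coinvariants of this resolution, and $\theta$ is induced by a map of resolutions.

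## 2. Roots of central elements

This section proves the following.

**Theorem 2.0.** *Let $(C,g)$ be a central pair with $\operatorname{cd}C<\infty$, and suppose it is not nilpotent. Then:*

*i) For every prime $p$ there are elements $g=g_0,g_1,g_2,\dots$ of $C$ with $g_{i+1}^p=g_i$.*

*ii) Every homomorphism from $C$ to a finite group kills $g$.*

Fix a prime $p$ and an integer $d\ge\operatorname{cd}C$. Let $h$ run through representatives of the conjugacy classes of solutions of $h^p=g$ in $C$. Write $C_h$ for the centralizer of $h$ in $C$, and consider the map
$$u:\coprod_hB(C_h/\langle g\rangle)\to BN.$$
The source is empty if $g$ has no $p$-th root.

**Lemma 2.1.** *The relative groups $H_i(u;\mathbb F_p)$ vanish for $i\ge d+2$.*

*Proof.* Adjoin a central $p$-th root $t$ of $g$, that is, put
$$C'=(C\times\mathbb Z)/\langle(g,-p)\rangle,\qquad t=(1,1).$$
Then $C$ is normal of index $p$ in $C'$, and $C'/\langle t\rangle=N$. By (7), the class of the pair $(C',t)$ is $pe$.

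Since $C$ is torsion-free, every nontrivial finite subgroup of $C'$ has order $p$. It has a unique generator of the form $h^{-1}t$ with $h\in C$, and such an element has order $p$ exactly when $h^p=g$. So the conjugacy classes of subgroups of order $p$ are indexed by our representatives $h$. The normalizer of $\langle h^{-1}t\rangle$ is $C'_h=C_h\langle t\rangle$, and $C'_h/\langle t\rangle=C_h/\langle g\rangle$.

We use Brown's theorem [4, X.7.4]. Suppose $\Gamma$ has finite virtual cohomological dimension and no subgroup $(\mathbb Z/p)^2$. Then restriction identifies the $p$-primary Farrell cohomology of $\Gamma$ with the product of those of the normalizers of its subgroups of order $p$, taken up to conjugacy. Farrell cohomology is ordinary cohomology above the virtual dimension. Therefore
$$H^i(C';\mathbb F_p)\cong\prod_hH^i(C'_h;\mathbb F_p)\qquad(i>d).$$
So the map $u':\coprod BC'_h\to BC'$ has $H^i(u';\mathbb F_p)=0$ for $i\ge d+2$.

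Now $u'$ is the pullback of $u$ to the circle bundle $BC'\to BN$. The Euler class $pe$ of this bundle is zero modulo $p$. By the relative Gysin sequence, $H^i(u;\mathbb F_p)$ injects into $H^i(u';\mathbb F_p)$. The lemma follows by duality over $\mathbb F_p$. ∎

*Proof of Theorem 2.0.* For a group $\Gamma$, let $\widehat H_*(\Gamma)$ be the homology of the $p$-adic completion of the integral chain complex of $B\Gamma$. An integral cohomology class of degree $i$ defines a homomorphism $\widehat H_i(\Gamma)\to\mathbb Z_p$.

Fix $m$ with $2m\ge d+2$. Call a central pair *essential* if $e^m:\widehat H_{2m}(N)\to\mathbb Z_p$ is nonzero. A pair that is not nilpotent is essential, because $e^m$ is then nonzero already on $H_{2m}(N;\mathbb Z)$. We claim:

> If $(C,g)$ is essential and $\operatorname{cd}C\le d$, then $(C_h,h)$ is essential for some $p$-th root $h$ of $g$.

Since $\operatorname{cd}C_h\le d$, the claim can be iterated, and this proves i).

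To prove the claim, let $Q$ be the mapping cone of $u$ on integral chains. It is a complex of free abelian groups. By Lemma 2.1 and induction on $r$, we have $H_i(Q/p^r)=0$ for $i\ge d+2$ and all $r$. The Milnor sequence then shows that the completion of $Q$ has no homology in these degrees.

Hence every $z\in\widehat H_{2m}(N)$ is represented by a $p$-adically convergent sum $\sum z_h$, where $z_h$ is a cycle in the completed chain complex of $C_h/\langle g\rangle$. If $e^m(z)\ne0$, then $e^m(z_h)\ne0$ for some $h$.

Let $e_h$ be the class of $(C_h,h)$, and let $\pi:C_h/\langle g\rangle\to C_h/\langle h\rangle$ be the projection. By (7), $\pi^*e_h$ is $p$ times the restriction of $e$. Thus
$$e_h^m(\pi_*z_h)=p^m\,e^m(z_h)\ne0\quad\text{in }\mathbb Z_p,$$
which proves the claim.

For ii), suppose $\varphi$ is a homomorphism to a finite group with $\varphi(g)\ne1$. Choose a prime $p$ dividing the order of $\varphi(g)$, and put $C_0=\varphi^{-1}\langle\varphi(g)\rangle$. A generator of a cyclic group of order divisible by $p$ is not a $p$-th power. So $g$ has no $p$-th root in $C_0$, and $(C_0,g)$ is nilpotent by i). Then $(C,g)$ is nilpotent by Lemma 1.2 ii), a contradiction. ∎

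## 3. Cycles made of short steps

Let a group $N$ act freely on a countable set $V$. Suppose $V$ carries an $N$-invariant adjacency relation which is symmetric and reflexive. Suppose also that each vertex is adjacent to at most $b$ vertices, itself included. An *$m$-path* is a sequence $(v_0,\dots,v_m)$ of distinct vertices in which consecutive terms are adjacent. We use the same word for the chain $v_0\wedge\dots\wedge v_m$.

**Theorem 3.0.** *If $m\ge4b^8$, then every cycle of $\Lambda_m(V)_N$ that is a linear combination of $m$-paths is a boundary.*

The assertion is linear algebra over $\mathbb Q$, so we may take $k=\mathbb R$. After replacing $V$ by the orbits of the vertices that occur in the cycle, we may assume that $V/N$ is finite. The proof cuts the paths by $m$ random families of hypersurfaces.

**Walls 3.1.** Let $K$ be the simplicial complex formed by the $m$-paths and their faces. We regard its points as finitely supported probability measures $\mu$ on $V$. With $d(\,,)$ the graph distance, put
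$$f_x(\mu)=\sum_v\mu(v)\,d(x,v)\qquad(x\in V).$$
On each simplex, $f_x$ is affine or identically infinite.

A *ball* is a pair $(x,r)$ with $m\le r\le2m$. Its underlying set is $\{f_x\le r\}\subset K$. Two vertices of one simplex are at distance at most $m$. It follows that:

- a ball centred at a vertex of a simplex contains that simplex;
- if a simplex meets a ball $(x,r)$, then all its vertices are within $3m$ of $x$.

A *system* is a totally ordered set of balls, in which each vertex is the centre of at least one ball and of boundedly many. A system covers $K$, and only finitely many of its balls meet a given simplex.

Given $\mu\in K$, let $(x,r)$ be the first ball of the system that contains $\mu$. We call $x$ the *label* of $\mu$, and we say that $\mu$ lies on the *wall* of the system if $f_x(\mu)=r$. In each simplex the wall is a closed polyhedron, and the label is locally constant off the wall.

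For systems $\mathcal B_1,\dots,\mathcal B_m$ with walls $W_1,\dots,W_m$, put
$$Y_0=K,\qquad Y_j=W_1\cap\dots\cap W_j.$$
The systems are *generic* if the following holds for all $q$ and $n$. Any $q$ of the hyperplanes $\{f_x=r\}$ given by their balls meet the affine span of any $n$-simplex in dimension $n-q$, or not at all.

Let $\Omega$ be the product of copies of $[0,1]$ indexed by $V\times\{1,\dots,m\}\times\mathbb N\times\{1,2\}$. The group $N$ acts on $\Omega$, preserving the product measure. A *random system* is a measurable $N$-equivariant function from $\Omega$ to systems, defined almost everywhere, with a bound on the number of balls per centre that is uniform on $\Omega$. We write $\mathbb E$ for expectation.

**Lemma 3.2.** *Let $m\ge4b^8$ and $\varepsilon>0$. There are random systems $\mathcal B_1,\dots,\mathcal B_m$, almost surely generic, such that $\mathbb E\,\#(Y_m\cap\sigma)<\varepsilon$ for every $m$-path $\sigma$.*

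*Proof of Theorem 3.0.* Take systems as in the lemma and fix a generic $\omega\in\Omega$. Cut each simplex of $K$ into convex cells along the hyperplanes of all the balls that meet it. These decompositions are compatible with faces.

For an open cell $c$, let $\lambda(c)$ be the largest $j$ with $c\subset Y_j$. Let $\ell(c)$ be the label of $c$ for the system $\mathcal B_{\lambda(c)+1}$ if $\lambda(c)<m$, and its label for $\mathcal B_m$ if $\lambda(c)=m$.

Suppose $c$ is a face of $c'$. Then $\lambda(c)\ge\lambda(c')$, because each $Y_j$ is closed. If moreover $\lambda(c)=\lambda(c')=j<m$, then $c$ lies off $W_{j+1}$, where the label is locally constant. So in that case $\ell(c)=\ell(c')$.

Define a chain map $\Phi_\omega$ from the oriented chains of $K$ to $\Lambda_*(V)$ in two steps. First replace a simplex by the barycentric subdivision of its cell decomposition. Then send a flag $c_0<\dots<c_q$ to $\ell(c_0)\wedge\dots\wedge\ell(c_q)$.

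Consider an $m$-path $\sigma$ and a flag $c_0<\dots<c_m$ in it. If $\lambda(c_0)<m$, then two of its cells have the same $\lambda$, hence the same label, and the flag contributes zero. So only flags that start at a point of $Y_m$ contribute. By genericity, such a point is interior to $\sigma$ and lies on exactly $m$ hyperplanes, which are transversal. It therefore starts $2^mm!$ flags. Consequently
$$\|\Phi_\omega(\sigma)\|_1\le2^mm!\cdot\#(Y_m\cap\sigma).\tag{10}$$

For each simplex $\tau$, the chain $\Phi_\omega(\tau)$ has coefficients bounded in $\omega$, and it involves only vertices within $3m$ of $\tau$. Hence $\Phi=\mathbb E\,\Phi_\omega$ is a well-defined chain map. It is $N$-equivariant and preserves the augmentation. Its source is a complex of projective $\mathbb RN$-modules and its target is a resolution. So $\Phi$ is equivariantly homotopic to the inclusion.

Let $z$ be the given cycle, and let $\phi$ be an invariant $m$-cocycle on $\Lambda_*(V)$. Then $\phi(z)=\phi(\Phi z)$. The chain $\Phi z$ is supported on a finite set of symbols that does not depend on $\varepsilon$. By (10), we get $|\phi(z)|\le\text{const}\cdot\varepsilon$, with a constant independent of $\varepsilon$. So $\phi(z)=0$ for every $\phi$, and $z$ is a boundary. ∎

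*Proof of Lemma 3.2.* Identify each $m$-path $\sigma=(v_0,\dots,v_m)$ with
$$\{1\ge s_1\ge\dots\ge s_m\ge0\}\subset\mathbb R^m,\qquad s_i=\mu(v_i)+\dots+\mu(v_m).$$
Write $\operatorname{vol}_q$ for $q$-dimensional Hausdorff measure in these coordinates. Then $\operatorname{vol}_m\sigma=1/m!$. Where $f_x$ is finite we have
$$f_x=d(x,v_0)+\sum_{i=1}^m s_i\bigl(d(x,v_i)-d(x,v_{i-1})\bigr),$$
so $f_x$ is $\sqrt m$-Lipschitz on $\sigma$.

The coordinates of $\Omega$ provide independent uniform variables $r_{x,j,l}\in[m,2m]$ and $t_{x,j,l}\in[0,1]$, for $x\in V$, $1\le j\le m$ and $l\ge0$. The system $\mathcal B_j$ will consist of some of the balls $(x,r_{x,j,l})$. We order them by decreasing $l$ and, for equal $l$, by increasing radius.

Such systems are almost surely generic. Indeed, if the linear parts of several functions $f_x$ on a simplex are dependent, then their level sets at independent uniform values almost surely have empty intersection. In particular, $Y_j\cap\sigma$ lies in boundedly many affine subspaces of dimension $m-j$, and $\operatorname{vol}_{m-j}(Y_j\cap\sigma)$ is bounded.

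With sums taken over all $m$-paths $\sigma$, put
$$\begin{aligned}
U_j(x,r)&=\sum_\sigma\operatorname{vol}_{m-j}\bigl(Y_j\cap\sigma\cap\{f_x\le r\}\bigr),\\
A_j(x,r)&=\sum_\sigma\operatorname{vol}_{m-j}\bigl(Y_{j-1}\cap\sigma\cap\{f_x=r\}\bigr),\\
D_j(x)&=\int_m^{2m}\max\bigl(U_j(x,r)-A_j(x,r),\,0\bigr)\,dr.
\end{aligned}$$

*First part: given $\delta>0$, we can arrange that $\mathbb E\,D_j(x)<\delta$ for all $j$ and $x$.*

Suppose $\mathcal B_1,\dots,\mathcal B_{j-1}$ have been built. Start with $\mathcal B_j=\{(x,r_{x,j,0}):x\in V\}$, and modify it in rounds $l=1,2,\dots$.

In round $l$, call $x$ a *candidate* if $t_{x,j,l}>t_{y,j,l}$ for all $y\ne x$ within distance $6m$ of $x$. This event has probability at least $b^{-6m}$. For each candidate $x$, put $r=r_{x,j,l}$, and add the ball $(x,r)$ if $U_j(x,r)>A_j(x,r)$ for the current system.

Distinct candidates are more than $6m$ apart, so no simplex meets two of the new balls. The new balls come first in the order. Thus inside a new ball the set $Y_j$ is replaced by $Y_{j-1}\cap\{f_x=r\}$, and outside the new balls it does not change.

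Consider the finite quantity
$$M=\sum_{\sigma\bmod N}\mathbb E\,\operatorname{vol}_{m-j}(Y_j\cap\sigma)\ \ge0.$$
Its change in round $l$ is a sum of expectations over the pairs $(\sigma,x)$ modulo $N$. Since $N$ acts freely, we may sum over $x$ modulo $N$ and over all $\sigma$. The variables of round $l$ are independent of each other and of all those used before. So the round lowers $M$ by at least
$$\frac{b^{-6m}}{m}\sum_{x\bmod N}\mathbb E\,D_j(x),$$
where $D_j$ refers to the system before the round. As $M$ stays nonnegative, these decrements tend to zero. After finitely many rounds we therefore have $\mathbb E\,D_j(x)<\delta$ for all $x$. We stop there and pass to $j+1$.

*Second part: counting points.* For $m\le R\le2m$, the coarea inequality gives $\int_m^RA_j(x,r)\,dr\le\sqrt m\,U_{j-1}(x,R)$. Hence
$$\int_m^RU_j(x,r)\,dr\le\sqrt m\,U_{j-1}(x,R)+D_j(x).\tag{11}$$
Fix $x$. Put $n=U_m(x,m)$, which is a nonnegative integer, and put $D=\sum_jD_j(x)$. Induction on $i$, using (11), yields
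$$U_{m-i}(x,R)\ge\frac{n\,(R-m)^i}{i!\;m^{i/2}}-m^{i/2}\sum_{j>m-i}D_j(x).$$
For $i=m$ and $R=2m$ this reads
$$U_0(x,2m)\ge m^{m/2}\Bigl(\frac n{m!}-D\Bigr).$$

On the other hand, a path that meets the ball $(x,2m)$ starts within $3m$ of $x$. There are at most $b^{3m}\cdot b^m$ such paths. Since $m\ge4b^8$,
$$U_0(x,2m)\le\frac{b^{4m}}{m!}\le\frac{m^{m/2}}{2\,m!}.$$
Together, the last two inequalities give $n\le\frac12+m!\,D$. Because $n$ is an integer, it follows that $n\le2\,m!\,D$. So $\mathbb E\,n\le2\,m!\,m\,\delta$.

Finally, a path $\sigma$ with first vertex $x$ lies in the ball $(x,m)$, so $\#(Y_m\cap\sigma)\le n$. It remains to take $\delta$ small. ∎

## 4. Central elements in groups of type FP

**Theorem 4.0.** *Let $(C,g)$ be a central pair with $C$ of type $FP$ over $\mathbb Q$. Then $(C,g)$ is nilpotent, and $N$ is of type $FP$ over $\mathbb Q$.*

**Corollary 4.1.** *The centre of a group of type $FP$ is finitely generated. In particular this holds for the fundamental group of any finite aspherical complex or closed aspherical manifold.*

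Both proofs use the following observation.

**Lemma 4.2.** *Let $L$ be $\mathbb Z$ or $\mathbb Q$, and let $(C,g)$ be a central pair with $C$ of type $FP_\infty$ over $L$. Then the trivial module has a resolution by finitely generated free $LN$-modules, and all its syzygies are $FP_\infty$ over $LC$.*

*Proof.* The element $g-1$ is a central nonzerodivisor of $LC$, and $LN=LC/(g-1)$. So $LN$ is $FP_\infty$ over $LC$.

Let $M$ be an $LN$-module that is $FP_\infty$ over $LC$. Then $M$ is a quotient of a finitely generated free $LN$-module, and the kernel is again $FP_\infty$ over $LC$. Iterate, starting from $M=L$. ∎

*Proof of Corollary 4.1.* Let $C$ be of type $FP$, with centre $Z$. Then $Z$ is torsion-free of rank at most $\operatorname{cd}C$. Choose a subgroup $A\cong\mathbb Z^r$ of $Z$ such that $Z/A$ is torsion. Divide by the elements of a basis of $A$ one at a time. Theorem 4.0 and Lemma 4.2 show that $\Gamma=C/A$ is $FP_\infty$ over $\mathbb Z$ and has finite rational dimension.

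Such a group has bounded torsion, by the following argument of Kropholler [12]. Take $d\ge\max(1,\operatorname{cd}_{\mathbb Q}\Gamma)$. Let $M$ be the $d$-th syzygy of $\mathbb Z$ in a resolution by finitely generated free $\mathbb Z\Gamma$-modules. Then $M$ is finitely presented, and $M\otimes\mathbb Q$ is projective. After clearing denominators, we find an integer $t\ge1$ such that $t\cdot\mathrm{id}_M$ factors through a free module.

Hence $t$ annihilates $H^i(H;\mathbb Z)$ for all $i>d$ and all subgroups $H\subset\Gamma$. So the order of every finite cyclic subgroup of $\Gamma$ divides $t$. Multiplication by $t$ therefore embeds $Z$ in $A$. ∎

*Proof of Theorem 4.0.* We first construct an eventually periodic resolution, as Eisenbud does for hypersurfaces [8]. Let $d=\operatorname{cd}_{\mathbb Q}C$, and let $M$ be the $d$-th syzygy in the resolution of Lemma 4.2.

Free $\mathbb QN$-modules have projective dimension at most one over $\mathbb QC$. By dimension shifting, so does $M$. Choose an exact sequence $0\to E_1\to E_0\to M\to0$ with $E_0,E_1$ finitely generated projective over $\mathbb QC$. The snake lemma for multiplication by $g-1$ gives an exact sequence
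$$0\to M\to E_1/(g-1)E_1\to E_0/(g-1)E_0\to M\to0.$$
Splicing copies of it, we obtain a resolution $P$ of $\mathbb Q$ by finitely generated projective $\mathbb QN$-modules which is periodic from degree $d$ on.

Add complementary projectives with zero differential and zero augmentation. Then $P$ becomes a direct summand of an augmented complex $F$ of finitely generated free modules. The differentials of $F$ are given by finitely many matrices. Let $T\subset N$ be a finite symmetric set that contains $1$ and the supports of all their entries. Call $v,w\in N$ adjacent if $v^{-1}w\in T$.

Define an equivariant chain map $\psi:F\to\Lambda_*(N)$ on basis elements $y$. In degree zero, $\psi(y)$ is the vertex $1$ multiplied by the augmentation of $y$. In higher degrees, put
$$\psi(y)=1\wedge\psi(\partial y).$$
The element $\partial y$ is a combination of terms $s\,y'$, with $s\in T$ and $y'$ a basis element. By induction, $\psi(y)$ is a linear combination of paths starting at $1$.

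The restriction of $\psi$ to $P$ is a map of projective resolutions. So for every $m$, each class in $H_m(N;\mathbb Q)$ is represented by a combination of $m$-paths. By Theorem 3.0, $H_m(N;\mathbb Q)=0$ for $m\ge4|T|^8$. Hence $(C,g)$ is nilpotent. Lemmas 1.2 i) and 4.2 now show that $N$ is of type $FP$ over $\mathbb Q$. ∎

## 5. Infinitesimal cohomology versus singular homology

**Theorem 5.0.** *Let $G$ be a group of finite virtual cohomological dimension $d$ that satisfies one of the conditions (a), (b), (c) of the introduction. Then $\operatorname{cd}_{\mathbb Q}N_g\le d-1$ for every $g$ of infinite order. For $n\ge0$ there are isomorphisms*
$$H^n_{inf}(kG,O/[O,O])\cong HP_n(kG)\cong\bigoplus_{[g]}\ \bigoplus_{i\equiv n\ (2)}H_i(C_g;k),$$
*where $[g]$ runs through the conjugacy classes of elements of finite order. In particular, if $G$ is torsion-free, then (2) and Burghelea's conjecture hold for $G$.*

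*Proof.* Every centralizer has rational dimension at most $d$. Let $g$ have infinite order. We show that $(C_g,g)$ is nilpotent.

Under (c), this is Theorem 4.0.

Otherwise, choose a subgroup $C_0\subset C_g$ of finite index with $\operatorname{cd}C_0\le d$, and a power $g^q\in C_0$ with $q\ge1$. By Lemma 1.2 ii), it is enough to show that $(C_0,g^q)$ is nilpotent.

Under (a), Theorem 2.0 ii) shows that every finitely generated subgroup of $C_0$ containing $g^q$ gives a nilpotent pair. Lemma 1.2 iii) then applies.

Under (b), we use Theorem 2.0 i). A sequence of successive $p$-th roots of $g^q$ would generate a copy of $\mathbb Z[1/p]$, so no such sequence exists.

The bound on $\operatorname{cd}_{\mathbb Q}N_g$ now follows from Lemma 1.2 i). By (8), the classes of infinite order contribute nothing to $HC_j(kG)$ for $j\ge d$. Moreover $HH_j(kG)=0$ for $j>d$, so $S:HC_{j+2}(kG)\to HC_j(kG)$ is an isomorphism for $j\ge d$.

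Thus $HP_n(kG)\cong HC_{n+2m}(kG)$ for large $m$, and (8) gives the second isomorphism of the theorem. The first is (1), which is [6, Theorem 3.0]. ∎

**Remark 5.1.** The proof treats one element at a time. Suppose $G$ is a counterexample to Burghelea's conjecture with $BG$ finite. Then $G$ contains an element $g\ne1$ with all three of the following properties:

- $g$ lies in a subgroup isomorphic to $\mathbb Z[1/p]$, for every prime $p$;
- $g$ dies in every finite quotient of $C_g$;
- $C_g$ is not of type $FP$ over $\mathbb Q$.

We have not excluded a counterexample of this kind.

## 6. The Chern character of a group algebra

For $n,m\ge0$, let $ch_n^m:K_n(kG)\to HC_{n+2m}(kG)$ be the Chern character to $HP_n(kG)$, followed by the projection to cyclic homology. For $n=0$ it comes from the Connes–Karoubi character, and for $n\ge1$ from the Jones–Goodwillie character. These are the two characters given a sheaf-theoretic description in [6, §§4–5]. No hypothesis on $G$ is needed in this section.

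**Theorem 6.0.** *For every group $G$, the component of $ch^m_n$ at any conjugacy class of infinite order is zero.*

*Proof.* Fix $\xi\in K_n(kG)$. It comes from a finitely generated subgroup, so we may assume that $G$ is countable. We claim that there is a finite set $T\subset G$, independent of $m$, with the following property: $ch_n^m(\xi)$ is represented in Connes' complex by a combination of tuples with entries in $T$.

For $n=0$, it suffices to consider the class of an idempotent matrix $a$. The character is then a scalar multiple of $\operatorname{tr}(a^{\otimes(2m+1)})$, and the claim is clear.

For $n\ge1$, recall the construction of the character ([10]; [14, §§8.4, 11.4]). The Hurewicz map sends $\xi$ to the class of a cycle of $\Gamma=GL_r(kG)$, for some $r$. One then applies an equivariant lift of the homogeneous bar complex of $\Gamma$ to the negative cyclic complex of the cyclic set $\Gamma^{\bullet+1}$. This lift is unique up to homotopy. Finally, one passes to coinvariants and takes the trace.

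For a nonempty set $E$, the negative cyclic homology of $E^{\bullet+1}$ is $k$ in degree zero and vanishes in positive degrees. By acyclic models, the lift can therefore be chosen naturally in the underlying set of $\Gamma$. It then sends a simplex $(\gamma_0,\dots,\gamma_n)$ to combinations of tuples formed from the $\gamma_i$.

So, for our fixed cycle, only finitely many matrices $\gamma_i^{-1}\gamma_j$ occur, whatever the value of $m$. Let $T$ consist of $1$ and the elements of $G$ that appear in their entries. This proves the claim.

Now let $g$ have infinite order. In $V=\langle g\rangle\backslash G$, declare $v$ adjacent to $vs$ for $s\in T\cup T^{-1}\cup\{1\}$. This relation is invariant under $N_g$, and each vertex has at most $2|T|+1$ neighbours.

By (9), the map $\theta$ carries the $g$-component of our representative to a combination of $(n+2m)$-paths. By Theorem 3.0 and 1.4, the $g$-component of $ch_n^m(\xi)$ therefore vanishes for all large $m$. Since $S\circ ch_n^{m+1}=ch_n^m$ and $S$ preserves components, it vanishes for all $m$. ∎

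## References

1. H. Alpert, *Growth in the universal cover under large simplicial volume*, preprint, 2022.
2. H. Bass, *Euler characteristics and characters of discrete groups*, Invent. Math. 35 (1976), 155–196.
3. S. Braun and R. Sauer, *Volume and macroscopic scalar curvature*, Geom. Funct. Anal. 31 (2021), 1321–1376.
4. K. S. Brown, *Cohomology of groups*, Graduate Texts in Math. 87, Springer, 1982.
5. D. Burghelea, *The cyclic homology of the group rings*, Comment. Math. Helv. 60 (1985), 354–365.
6. G. Cortiñas, *Periodic cyclic homology as sheaf cohomology*, arXiv preprint, 1998.
7. B. Eckmann, *Cyclic homology of groups and the Bass conjecture*, Comment. Math. Helv. 61 (1986), 193–202.
8. D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980), 35–64.
9. A. Engel and M. Marcinkowski, *Burghelea conjecture and asymptotic dimension of groups*, J. Topol. Anal. 12 (2020), 321–356.
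10. T. Goodwillie, *Relative algebraic K-theory and cyclic homology*, Ann. of Math. 124 (1986), 347–402.
11. R. Ji, *Nilpotency of Connes' periodicity operator and the idempotent conjectures*, K-Theory 9 (1995), 59–76.
12. P. H. Kropholler, *On groups of type $(FP)_\infty$*, J. Pure Appl. Algebra 90 (1993), 55–67.
13. P. A. Linnell, *Decomposition of augmentation ideals and relation modules*, Proc. London Math. Soc. 47 (1983), 83–127.
14. J.-L. Loday, *Cyclic homology*, Grundlehren Math. Wiss. 301, Springer, 1992.
15. A. Nabutovsky, *Linear bounds for constants in Gromov's systolic inequality and related results*, Geom. Topol. 26 (2022).
16. OpenAI, preprint on the Bass trace conjecture, 2026. Cited from memory, for attribution only.
17. P. Papasoglu, *Uryson width and volume*, Geom. Funct. Anal. 30 (2020), 574–587.
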